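# Non-uniqueness of Lions' weak solutions of the two-dimensional Navier–Stokes equations with density-dependent viscosity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, consider the unforced system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\pi=\operatorname{div}(2\mu(\rho)Du),\qquad \operatorname{div}u=0,\tag{1}$$
where $Du=\frac12(\nabla u+\nabla u^T)$ and $\mu$ is continuous and positive. A *Lions weak solution* has $\rho\in L^\infty$ and $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, solves the initial value problem in distributions, and satisfies
$$\tfrac12\int\rho|u|^2(t)+\int_0^t\!\!\int2\mu(\rho)|Du|^2\le\tfrac12\int\rho_0|u_0|^2.\tag{2}$$

Lions [L] proved global existence and left uniqueness open, even in two dimensions. The numerical schemes of Liu–Walkington [LW] and Soga [So] converge to weak solutions along subsequences, which raises the same question.

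**Previous results.**

- For *constant* viscosity in two dimensions, uniqueness is known. Danchin–Mucha [DM] treat bounded densities and $u_0\in H^1$. For $u_0\in L^2(\mathbb R^2)$ and density bounded away from zero, Hao–Shao–Wei–Zhang [HSWZ] proved uniqueness of Lions' solutions. See also [Šk, W].
- For *variable* viscosity, there are regularity and well-posedness results under additional hypotheses such as small viscosity variation [D, AZ, PW]. Peng–Wang [PW] (November 2026) record the uniqueness problem as open.
- Non-uniqueness in the energy class is known in *three* dimensions, with force [ABC] and without [HWY, HQSZ]. Li [Li] constructs non-unique inhomogeneous flows in three dimensions, with densities only in $L^p$, $p$ near $1$, and no energy inequality.

We answer Lions' two-dimensional uniqueness question for variable viscosity in the negative.

**Theorem.** *There is an absolute constant $M$ with the following property. Let $J\subset(0,\infty)$ be a compact interval, and let $\mu:J\to(0,\infty)$ be continuous with $\max\mu/\min\mu>M^2$. For every $T>0$ there are a measurable $\rho_0:\mathbb T^2\to J$ and a divergence-free $u_0\in C\cap H^1(\mathbb T^2)$ for which (1) has two distinct Lions weak solutions on $[0,T]$. Both satisfy*
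$$\rho\in J\ \text{a.e.},\qquad u\in C([0,T]\times\mathbb T^2)\cap L^\infty(0,T;H^1),$$
*and (2) holds with equality for every $t$.*

There is no force and no vacuum. The theorem applies, for a suitable $J$, to every continuous law on $(0,\infty)$ with $\sup\mu/\inf\mu=\infty$. Examples are $\mu=\rho^\gamma$ with $\gamma\ne0$, and $\mu=1+\rho$. For a suitable smooth $\mu$, the density can be arbitrarily close to a constant. Adding a variable gives the same result on $\mathbb T^3$.

The initial density is rough and is produced by the construction. We do not settle the case of small viscosity contrast.

**Method.** We use convex integration by laminates, in the spirit of [MŠ, DS]. The objects being laminated are entire time histories of strain rate and stress along a particle path, for two solutions at once.

Sections 2–6 use only ordinary differential equations and one-dimensional approximation arguments. They show that layered mixtures can be programmed to give an open set of stress histories. Perfectly slipping layers then provide a switch, which lets one mixture follow two histories. A layer of small positive viscosity imitates perfect slip up to an error that the same construction can absorb. Section 7 turns this recursion into solutions of (1).

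Amplification of gradients by iterated lamination goes back to [F, AFS]. Our use of Runge's theorem follows an idea of Glass–Horsin [GH]. Cascades through infinitely many scales also underlie the different constructions [C, HQSZ].

**Conventions.** If $(\rho,u)$ solves (1), then $(\rho(\kappa t),\kappa u(\kappa t))$ solves it with viscosity $\kappa\mu$. So we assume $\min\mu<M^{-1}$ and $M<\max\mu$. Fix a measurable map $\varrho:[M^{-1},M]\to\operatorname{int}J$ with $\mu(\varrho(m))=m$. All viscosities prescribed below lie in an absolute compact range, which determines $M$.

Functions of time are smooth. We freely extend them to larger intervals by a linear extension operator bounded in every $C^n$.

## 2. Laminates of time histories

A *motion* on $[0,L]$ is a triple $z=(\rho,v,\sigma)$, where $\rho$ is a number and
$$v(t)=a+ib,\qquad \sigma(t)=q+ip .$$
Its *input* is $(a,p)$, its *output* is $(b,q)$, and its *power* is $\Pi=qa+pb$. In Section 7, $v$ and $\sigma$ will be the strain rate and stress in the frame of a material line. The input consists of the components that must be continuous across that line.

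A motion is *true* if $\rho\in J$ and $\sigma=\mu(\rho)v$. "True of viscosity $m$" means that $\rho=\varrho(m)$. A *shear motion* is one with input $(0,1)$.

We use two operations.

- *Turning* replaces $(v,\sigma)$ by $e^{i\beta}(v,\sigma)$, where $\beta(0)$ is arbitrary and
$$\dot\beta=a\sin\beta+b(\cos\beta-1).\tag{3}$$
For $w=\cot(\beta/2)$ this reads $\dot w=b-aw$. Turnings can be composed and inverted.
- A *time change* with *clock* $\varphi$, where $\dot\varphi>0$, replaces $(v,\sigma)$ by $\dot\varphi\,(v,\sigma)\circ\varphi$.

A *pair* consists of two motions, the *branches* $A$ and $B$, which have the same density and agree on some $[0,\tau]$ with $\tau>0$. For fixed $\tau$, these form a Fréchet space $Z_\tau$. A single motion is identified with the *diagonal* pair.

Pairs are turned with a common initial angle. They are time-changed with two clocks that agree near $0$ and start at $0$. For diagonal pairs, any common starting value is allowed.

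A *laminate* is a finite binary tree of pairs with the following property. Each non-terminal node, after a turning, has the same input as its two children and is a convex combination of them with positive weights. The weight of a leaf is the product of the weights above it. Membership of a node in a class of pairs is understood up to turning.

A finite convex combination of pairs with a common input gives a laminate. A time change of the root induces one of the whole laminate. Since $\Pi$ is affine when the input is fixed, the power of the root is the weighted sum of the powers of the leaves. Hence the inequality
$$|v|^2+|\sigma|^2\le C\,\Pi\tag{4}$$
passes from the leaves to the root, with the same constant. True motions satisfy (4).

A *machine* is a finite binary tree with prescribed nonnegative weights and initial angles. Each leaf has a prescribed density and a law $\sigma=mv+r(t)$ with $m>0$. Every laminate defines a machine: at true leaves take the true law, and at other leaves take $m=1$ and $r=\sigma-v$.

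**Lemma 1.** *The input at the root of a machine determines all its motions. They depend continuously, in every $C^n$, on that input and on the weights, including zero weights. Data that agree on $[0,\tau]$ give motions that agree there.*

*Proof.* Identify $\mathbb C$ with $\mathbb R^2$ and freeze the angles. By induction, each node obeys a law $\sigma=\nu v+\tilde r$ with $\nu$ symmetric positive definite. Indeed, the common input determines the outputs of the children, and averaging gives such a law with
$$v\cdot\nu v=\min\Big\{\sum\theta_j\,v_j\cdot\nu_jv_j:\ a_j=a,\ \sum\theta_jb_j=b\Big\}.\tag{5}$$
All coefficients are smooth in the angles and weights. Equations (3) are therefore a smooth ODE on a torus. ∎

**Lemma 2.** *Distinguish one leaf of a laminate. Any perturbation of the root extends to a laminate with the same weights and initial angles, in which the other leaves keep their densities and laws. All nodes depend continuously on the root in every $C^n$. Agreement of the branches on $[0,\tau]$ is preserved.*

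*Proof.* Descend from the root to the distinguished leaf. At each node, Lemma 1 determines the child that is off this route. Subtraction determines the other child. ∎

## 3. Programmable shear motions

Consider the densities and outputs of single shear motions on $[0,L]$ that are roots of laminates with only true leaves. They form a convex set. Let $\mathcal C_L$ be its closure, among smooth outputs, in $\mathbb R\times C^k$. Call a shear motion *programmable* if it is an interior point of $\mathcal C_L$. Restrictions of programmable motions to subintervals are programmable.

**Proposition 3.** *There are absolute $k\ge2$, $r_0>0$ and $e_0=(b_0,q_0)\in C^\infty[0,1]$ with $b_0>0$, and a nonempty open interval $I_0\subset J$, such that every shear motion with density in $I_0$ and output within $r_0$ of $e_0$ in $C^k$ is programmable.*

*Proof.* **Step 1: an amplifier.** Fix small absolute constants $\eta\gg\theta>0$. For $N\ge1$ and a choice of sign, define a machine $\mathfrak M'$ with true leaves as follows.

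- The root, turned by an angle $\alpha_{-1}$ with $\alpha_{-1}(0)=\pm\pi/6$, is node $0$.
- Node $i<N$ splits into a leaf of viscosity $1$ and a node of weight $\theta$. That node is turned, initially by $\pi/2$, and splits into a leaf of viscosity $1/4$ and a node of weight $\theta$. The latter, turned initially by $-\pi/2$, is node $i+1$. Write $\alpha_i\in\mathbb R^2$ for these two angles.
- Node $N$ is a leaf of viscosity $1$.

The machine $\mathfrak M$ differs only at node $N$, which now splits into a leaf of viscosity $1$ and a node of weight $\delta^3$, where $\delta\ll\theta$. This last node is turned by an angle $\beta$ with $\beta(0)=\pi$, and splits equally into leaves of viscosities $\delta^2$ and $2\delta^2$.

Run both machines with input $(0,1)$ for all $t\in\mathbb R$, and call the outputs $O$ and $O'$. Let $\nu_i$ be the law of node $i$. For all angles and $i<N$ we have $\nu_i=I+\mathcal O(\theta)$, so $O$ and $O'$ are uniformly bounded. In $\mathfrak M$,
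$$\nu_N=I-\delta f(\beta)\operatorname{diag}(0,1)+\mathcal O(\delta^2),\qquad f(\beta)=\big(\tfrac32\sin^2\beta+\tfrac43\cos^2\beta\big)^{-1}.\tag{6}$$

We have $v_{i+1}=B_iv_i$, where $B_i$ is a smooth function of $(\alpha_i,\nu_{i+1})$. Likewise $\dot\alpha_i$ is linear in $v_i$, with coefficients smooth in $(\alpha_i,\nu_{i+1})$. Differentiating (5) gives
$$d\nu_i=\theta^2B_i^T\,d\nu_{i+1}\,B_i+\mathcal O(|d\alpha_i|).\tag{7}$$

For $j\le N$, regard $(\alpha_{-1},\dots,\alpha_{j-1},\nu_j)$ as independent parameters in the convex set
$$\sum_{i<j}|\alpha_i-\alpha_i(0)|\le\eta,\qquad |\nu_j-I|\le\eta.\tag{8}$$
On this set $B_i=\operatorname{diag}(1/4,4)+\mathcal O(\eta)$ and $v_0=(\mp\frac12,\frac{\sqrt3}2)+\mathcal O(\eta)$. In the basis $(1,1),(-1,1)$, all their entries are positive and bounded below.

By (7), $\sum_i|d\nu_i|\le C(\sum_i|d\alpha_i|+|d\nu_j|)$. Consequently a change of parameters multiplies each entry of a product $B_{l-1}\cdots B_i$ by
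$$\exp\mathcal O\Big(\sum_{n<j}|\Delta\alpha_n|+|\Delta\nu_j|\Big).\tag{9}$$
Let $V_i=|v_i(0)|$ in $\mathfrak M'$, let $E_i=\theta^{2i}V_i^2$, and set $V_{-1}=E_{-1}=1$. Then $3\le V_{i+1}/V_i\le5$ for $i\ge0$. By positivity and (9), $|B_{l-1}\cdots B_i|\le CV_l/V_i$ on (8). Here and in Step 2, constants are independent of $N$ and $\delta$.

**Step 2: comparison of the two machines.** On (8) we have $\sum_{i<j}|\dot\alpha_i|\le CV_j$. Thus both machines satisfy (8) for $|t|\le c/V_j$. Put $D=\sum_{i<j}E_i|\alpha_i-\alpha_i'|$. Iterating (7), and then differentiating the product that defines $v_i$, gives
$$|\nu_i-\nu_i'|\le C\frac{D+E_j}{E_i},\qquad |v_i-v_i'|\le CV_i\frac{D+E_j}{E_i}.$$
Hence $|\dot D|\le CV_j(D+E_j)$. For $|t|\le c/V_j$ it follows that $D\le CE_jV_j|t|$ and $|O-O'|\le CE_j$. Choosing $j$ according to $t$ yields an absolute $s_0\ge1$ with
$$|O-O'|(t)\le CE_N(1+V_N|t|)^{s_0}\qquad(t\in\mathbb R).\tag{10}$$
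For $|t|\le c/V_N$, the bound on $D$, together with (6) and (9), gives
$$O-O'=-\delta E_Nf(\beta)\,n_\pm+\mathcal O\big(E_N(\delta^2+V_N|t|)\big).\tag{11}$$
Here $E_Nn_\pm$ is the derivative of $O'(0)$ with respect to $\nu_N$ in the direction $\operatorname{diag}(0,1)$.

By (7), the corresponding derivative of the law $\nu$ of the root is $\theta^{2N}g\otimes g$, where $|g|\asymp V_N$ and $g$ has direction close to $(\pm1,\sqrt3)$. The output is $(1,\nu_{12})/\nu_{22}$. Therefore $|n_\pm|\asymp1$, and $n_\pm$ has direction close to $(-\sqrt3,\pm1)$.

Let $P_N\asymp V_N$ be the second component of $v_N(0)$ in $\mathfrak M'$, and set $x=\delta^{-2}P_Nt$. On bounded $x$-intervals, (3) gives
$$d\beta/dx=f(\beta)(\cos\beta-1)+\mathcal O(\delta).$$
Let $\beta_*$ solve the limiting equation with $\beta_*(0)=\pi$. By (10) and (11), the function $(O-O')/(\delta E_N)$ is bounded by $C(1+|x|)^{s_0}$. Its difference from $-f(\beta_*(x))n_\pm$ tends to zero as $\delta\to0$, locally uniformly in $x$ and uniformly in $N$.

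**Step 3: every high frequency occurs.** Since $(\cot(\beta_*/2))'=f(\beta_*)$, the function $f_*=f(\beta_*)-f(0)$ is integrable and nonzero. Choose $\lambda>0$ with $\hat f_*(\lambda)\ne0$. Choose a real bump $\psi_0\in C_c^\infty(1,2)$, concentrated near $1$, such that
$$J_l=\int c^l\psi_0(c)\hat f_*(c\lambda)\,dc\ne0\qquad(l=0,1).$$

We have $P_N\to\infty$, and $P_{N+1}\le CP_N$ by (9). So for every large integer $\zeta$ and each sign, we can choose $N$ with $c_\pm:=\lambda\delta^{-2}P_N/\zeta\in[1,C]$. Put $\psi_\pm(c)=c_\pm^{-1}\psi_0(c/c_\pm)$ and
$$K_\pm=\int_{\mathbb R}\Big(\int\psi_\pm(c)\operatorname{diag}(1,c)e^{-ic\zeta t}\,dc\Big)(O-O')(t)\,dt\in\mathbb C^2 .$$
The inner integral is a Schwartz function of $x$ with integral zero. Step 2 gives
$$K_\pm=-\delta^3E_NP_N^{-1}\big[\operatorname{diag}(J_0,c_\pm J_1)\,n_\pm+o(1)\big]\qquad(\delta\to0),$$
uniformly in $N$. For small $\delta$, the two bracketed vectors are uniformly independent. Fix such a $\delta$. Since $3^N\le C\zeta$, there are absolute $s,\zeta_0$ with
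$$|(K_+,K_-)^{-1}|\le\zeta^s\qquad(\zeta\ge\zeta_0).\tag{12}$$
Thus each $\zeta\ge\zeta_0$ has four associated machines.

**Step 4: synthesis.** Multiplying all viscosities of a machine by $c$ and translating time by $y$ preserves the input $(0,1)$. It changes the output to
$$O^{c,y}(t)=\operatorname{diag}(1/c,1)\,O((t-y)/c).$$
Let $\chi\ge0$ be a mollification of $1_{[-\pi,\pi]}$ that equals $1$ on $[-2,2]$. For positive integers $R,\zeta$,
$$\int\chi(y/R)e^{i\zeta y}\,dy=0.\tag{13}$$

Set $\bar O_\pm=\int\psi_\pm(c)(O-O')^{c,0}\,dc$. Integration by parts in $c$ gives $|\partial_t^n\bar O_\pm|\le C_n|t|^{-n}$, uniformly in $\zeta$. It follows that, for every $n$,
$$\Big\|\int\bar O_\pm(t-y)\chi(y/R)e^{i\zeta y}\,dy-K_\pm e^{i\zeta t}\Big\|_{C^n[0,1]}\le C_n(R\zeta)^{-n}.\tag{14}$$
Indeed, substituting $t-y=ct'$ and integrating first in $c$ shows that the integral tends to $K_\pm e^{i\zeta t}$ as $R\to\infty$. The difference between its values at $R$ and $2R$ is estimated by repeated integration by parts in $y$.

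Define a probability measure on machines as follows. Choose $\zeta\ge\zeta_0$ with weight proportional to $\zeta^{-2}$, and choose one of its four machines uniformly. Choose $c$ uniformly in a fixed interval $[1,C]$ containing the supports of all $\psi_\pm$. Choose $y$ with density proportional to $\chi(y/R)$.

The mean output $e_0$ is smooth, because the outputs are uniformly bounded. It has $b_0>0$. The mean density $\bar\rho$ lies in $\operatorname{int}J$.

Fix an integer $k\ge s+2$. Every smooth $h:[0,1]\to\mathbb R^2$ has a smooth $2\pi$-periodic extension, linear in $h$, of the form
$$\operatorname{Re}\sum_{\zeta\ge\zeta_0}h_\zeta e^{i\zeta t},\qquad |h_\zeta|\le C\zeta^{-k}\|h\|_{C^k}.$$
To remove the finitely many low modes, add functions supported outside $[0,1]$.

Write $h_\zeta=A_+K_++A_-K_-$. Add the signed measure
$$\operatorname{Re}(A_\pm e^{i\zeta y})\,\psi_\pm(c)\chi(y/R)\,dc\,dy$$
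to the corresponding machine $\mathfrak M$, and subtract it from $\mathfrak M'$. By (12), the result is a probability measure when $\|h\|_{C^k}$ is small. By (13), the mean density is still $\bar\rho$. By (14), the mean output is $e_0+h+\mathcal Rh$, where the linear operator $\mathcal R$ is smoothing and has norm at most $1/2$ on $C^k$ once $R$ is fixed large.

All sums and integrals of outputs converge in $C^k$. Inverting $I+\mathcal R$ shows that $\mathcal C_1$ contains $\{\bar\rho\}$ times a $C^k$-ball about $e_0$ of absolute radius $2r_0$. Convex combinations with the true shear motions whose densities are the endpoints of $J$ give $I_0$. ∎

From now on $k$ is fixed, and "within $r$" refers to the $C^k$ norm. We suppress densities until Section 6, since densities at the leaves determine all others by averaging.

## 4. Reduction to shear motions

A motion with $a=0$ and $p>0$ is a time change of a shear motion, with clock $\int_0^tp$.

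A *bridge* is a laminate of the following form. The root splits into $H_1$ and $Y$. The node $Y$, turned by $\gamma$, splits into $H_2$ and a true leaf. Each $H_j$, turned by $\beta_j$, has $a=0$ and $p>0$. The angles $\gamma,\beta_1,\beta_2$ never belong to $\pi\mathbb Z$.

**Lemma 4.** *Every pair sufficiently close to the root of a bridge is the root of a bridge with the same weights and initial angles. The leaves depend continuously on the root in every $C^n$, and agreement of the branches on $[0,\tau]$ is preserved.*

*Proof.* The input of $H_1$ is that of the root. Its constraint is $b=a\cot\beta_1$, which together with (3) determines its $v$. Subtraction gives the $v$ of $Y$. In the same way we find the $v$ of $H_2$ and of the true leaf, and hence the stress of the true leaf.

We now know the component $p$ of $Y$ in two frames. Since $\sin\gamma\ne0$, this determines the stress of $Y$. Subtraction gives the stresses of $H_1$ and $H_2$. A density perturbation is assigned to $H_1$. ∎

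For $e=(b,q)$ on $[0,\ell]$ with $b>0$, and $0<\tau_0<\ell$, let $\mathcal E(e,r,\tau_0)$ be the set of shear pairs in $Z_{\tau_0}$ whose two outputs are within $r$ of $e$.

**Lemma 5.** *Fix $\mathcal E=\mathcal E(e,r,\tau_0)$, numbers $0<\tau<L$, and one of the constant inputs $(0,1)$, $(1,0)$ on $[0,L]$. There is a motion $z^\circ$ with this input, arbitrarily $C^k$-close to the true motion of viscosity $1$, and there is $r'>0$, with the following property.*

*Every pair in $Z_\tau$ within $r'$ of $z^\circ$ is the root of a laminate whose leaves are true, except for the leaves $H_1,H_2$ of one bridge. These are time changes of elements of $\mathcal E$, with clocks less than $\ell$. The tree, weights and viscosities are fixed, and the viscosities lie in $[1/2,2]$. Diagonal roots give diagonal laminates.*

*Proof.* **A bridge.** Choose a clock $\varphi:[0,L]\to[0,\ell)$ with $\varphi(0)=0$ and $\varphi(\tau)>\tau_0$. Let $H$ be the resulting time change of the shear motion with output $e$. Consider its turnings by the angles $\gamma_j$ with $\cot(\gamma_j/2)=j+\int_0^tb_H$, for $j=1,2$. These angles are distinct and lie in $(0,\pi)$.

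In the second frame, put $Y=(1-\epsilon)H+\epsilon K$, where $K$ is true of viscosity $1$ and has the same input as $H$. Turn $Y$ with initial angle $\gamma_1(0)-\gamma_2(0)$. Let $H_1$ have the same $a,p,q$ as the turned $Y$, and $b=a\cot\beta_1$, where $\beta_1(0)=-\gamma_1(0)$.

For small $\epsilon$, the motion $z_*=(H_1+Y)/2$ is the root of a bridge whose leaves $H_j$ are as close to $H$ as we wish, up to turning. Moreover $z_*$ has $a<0$. By Lemma 4, every pair in $Z_\tau$ that is $C^k$-close to $z_*$ is the root of a bridge of the required kind.

**Moving between true motions.** Represent $v$ by a path $\omega=x+iy$ in the upper half-plane, through $v=(\dot y+i\dot x)/y$. A direct calculation shows that turning with $\cot(\beta/2)=(x-\xi)/y$, where $\xi\in\mathbb R$, corresponds to the hyperbolic isometry $\omega\mapsto-1/(\omega-\xi)$.

Multiplying the viscosity of a true motion by $e^s$, while keeping its input, replaces its path by $x+ie^sy$. This is the time-$s$ flow of the hyperbolic gradient $y^2\nabla\log y$.

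Start with viscosity $1$ and change it to $e^s$. Then turn, change the viscosity back to $1$, and turn back by the inverse isometry. The path is moved by the map
$$\omega\mapsto\omega+s\,y^2\nabla\log|\omega-\xi|^2+\mathcal O(s^2).$$
By the Lie–Trotter formula, finite compositions of these maps approximate the flow of any field
$$2y^2\,\overline{R(\omega)},\qquad R(\omega)=\sum_j\frac{c_j}{\omega-\xi_j},\quad c_j,\xi_j\in\mathbb R.$$
The approximation holds in every $C^n$ on compact sets on which the flow exists.

Such functions $R$ approximate any holomorphic function uniformly near an embedded arc. To see this, apply Runge's theorem to a neighbourhood of the arc and its reflection, with a real pole. Then symmetrize, and approximate higher-order poles by difference quotients.

Turn the true motion of viscosity $1$ with the given constant input so that $a<0$, and let $\omega_0$ be its analytic path. Let $\omega_1$ be an analytic path $C^{k+1}$-close to that of the true motion of viscosity $1$ having the input of $z_*$. The arcs $\omega_s=(1-s)\omega_0+s\omega_1$ have $\dot y<0$, so they are embedded.

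The function $\overline{\partial_s\omega_s}/(2y^2)$ on the arc $\omega_s$ extends holomorphically to a neighbourhood of uniform size, continuously in $s$. Approximate these extensions by functions $R$, piecewise constantly in $s$. We obtain a finite chain of true motions whose last path is arbitrarily $C^{k+1}$-close to $\omega_1$. Consecutive members of the chain have a common input after turning.

**The machine.** Let the $j$-th node split into a true leaf with the $j$-th viscosity of the chain and the next node, which has weight $\theta$. Use the turnings of the chain. At the end put a leaf with law $\sigma=v+\sigma_*-v_*$.

For $\theta=0$, the root is true and the last leaf is close to $z_*$. For small $\theta>0$, Lemma 1 gives $z^\circ$. Lemma 2 then gives $r'$. ∎

## 5. The switch

A *slip pair* has $p=0$, $a=\dot\varphi>0$ and $q=c(\varphi)a$ in each branch. The initial clock value $\varphi(0)$ and the function $c$, called the *resistance*, must be the same in both branches.

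**Proposition 6.** *Let $c_0>0$ be smooth on $[0,1]$, and let $r_1>0$. There are $0<\tau_1<\tau_0<\ell\le1$, constants $r_2,C_1>0$, and an output $e_1$ on $[0,\ell]$ with positive first component, such that the following holds.*

*Every shear pair in $Z_{\tau_0}$ with $A$-output $e_1$ and $B$-output within $r_2$ of $e_1$ is the root of a laminate with a fixed tree and fixed weights. One leaf is true of viscosity $1$, with $|v|\ge1/C_1$. The other four are slip pairs in $Z_{\tau_1}$ satisfying*
$$0<\varphi<1,\qquad \|c-c_0\|_{C^k}<r_1,\qquad a\ge1/C_1,\qquad\|v\|_{C^k}\le C_1.$$

*Proof.* **Step 1: a unit that bifurcates.** For each $\kappa\in\{0,\frac12\}$ we construct a motion with $a=0$, called a *unit*. After turning by an angle $\gamma$, it splits into a true leaf of viscosity $1$ and weight $\kappa$ (absent if $\kappa=0$), and two layers of weight $(1-\kappa)/2$ each. These layers, turned by $\beta_\pm$, are slip motions with resistance $c_0$.

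Normalize time so that $a=-1$ after the turning by $\gamma$. In that frame the unit has $b=\cot\gamma$, and (3) gives $\dot\gamma=\cot\gamma-1/\sin\gamma$. Take $\gamma(0)=\pi/4$, and write
$$w_\pm=\cot(\beta_\pm/2)=m(1\pm d),\qquad p=mP.$$
By (3), the two layers have $b_\pm=\dot w_\pm-w_\pm$, and we may take their clocks to be
$$\varphi_\pm=\tfrac12+t-\log(1+w_\pm^2).$$

The condition on the mean of $b$ is
$$\dot m=A:=m+\frac{\cot\gamma-\kappa mP}{1-\kappa}.$$
The slip conditions $p=-c_0(\varphi_\pm)\dot\varphi_\pm\sin\beta_\pm$ follow from $m\dot w_\pm=F(\pm d)$, where
$$F(d)=\frac{1+w^2}{2(1+d)}\left(1+\frac{(1+w^2)P}{2(1+d)\,c_0\big(\frac12+t-\log(1+w^2)\big)}\right),\qquad w=m(1+d).$$

At $t=m=d=0$ and $P=-2c_0(\frac12)$, we have $F=0$, $F_P\ne0$ and $F_d=\frac12$. The average of the two equations, $mA=\frac12(F(d)+F(-d))$, therefore determines a smooth function $P(t,m,d)$ near the origin. Their difference leaves the system
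$$\dot m=A(t,m,d),\qquad m^2\dot d=d\,G(t,m,d),\qquad A(0)>0,\quad G(0)=\tfrac12,\tag{15}$$
with $A$ and $G$ smooth.

Use $m$ as the independent variable. Solve backwards from $(t,m,d)=(0,\eta,\eta)$, with $\eta>0$ small. Then $0<d\le Ce^{-1/(Cm)}$. Differentiating (15) inductively shows that all derivatives of $t(m)$ are bounded and that $|d^{(n)}(m)|\le C_nm^{-2n}d(m)$. The solution thus continues smoothly to $m\le0$ with $d=0$.

At $m=0$ the turned unit has $p=0$ and $q<0$. So near that time, the unturned unit has positive shear stress $p\cos\gamma-q\sin\gamma$. Change time so that it becomes a shear motion.

Restrict both units to a short interval $[0,\ell]$, with $m=0$ at $\tau_1=\ell/3$, and put $\tau_0=2\ell/3$. On $(\tau_1,\ell]$ we then have
$$\varphi_->\varphi_+,\qquad \sin\beta_\pm>0,\qquad\sin\gamma>0,\qquad\cos\gamma+\Gamma\sin\gamma<0,\tag{16}$$
where $\Gamma=\frac{1-\kappa}2(\cot\beta_++\cot\beta_-)$. The last inequality holds because $w_\pm$ are small and positive.

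Let $e_1$ be the average of the outputs of the two units. Form two branches by interchanging the trajectories $+$ and $-$ between the two layers of each unit. This does not change the root. The branches agree until $\tau_1$. After $\tau_1$, each layer *leads* in one branch, where its clock is $\varphi_-$, and *lags* in the other.

**Step 2: equations for a perturbed output.** Suppose that at some time $t\ge\ell/2$, in one branch, we know the angles, the clocks, the output of the root, and the current resistances of the lagging layers. We show that these determine everything else.

In the turned frame of a unit, the stresses must satisfy $q=\kappa a-\Gamma p$. In terms of the output $(b_\kappa,q_\kappa)$ of the unturned unit, this reads
$$(\cos\gamma+\Gamma\sin\gamma)\,q_\kappa+\kappa\sin\gamma\;b_\kappa=\sin\gamma-\Gamma\cos\gamma .$$
By (16), the equation for $\kappa=0$ determines $q_\kappa$ for that unit. The prescribed average determines it for the other unit. The equation for $\kappa=\frac12$ and the prescribed average then determine both values of $b_\kappa$.

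We now know $a,b,p$ for each turned unit, and hence its true leaf. Its lagging layer is determined by
$$\dot\varphi=-\frac{p}{c(\varphi)\sin\beta},\qquad \dot\varphi=a\cos\beta-b\sin\beta.\tag{17}$$
Subtraction gives $b$ for the leading layer. For that layer, the second equation in (17) gives $\dot\varphi$, and we use the first to *define* its resistance at the current clock value.

**Step 3: continuation.** Choose $\tau_0=t_0<\dots<t_n=\ell$ so that $\varphi_+(t_{j+1})<\varphi_-(t_j)$ in both unperturbed units. Up to time $\tau_0$, use the unperturbed laminate.

Suppose both branches have been constructed up to $t_j$ and are close to the unperturbed ones. Until $t_{j+1}$, a lagging layer needs only resistance values that were already defined in the other branch by time $t_j$.

Step 2 and (3) therefore give, in each branch, a smooth ODE for the angles and clocks on $[\ell/2,t_{j+1}]$. As $r_2\to0$, its right side converges in $C^k$ to the unperturbed one. Its solution extends the previous solution and converges in $C^{k+1}$. The newly defined resistances extend the previous ones smoothly and converge to $c_0$ in $C^k$.

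After $n$ steps, extend the resistances to $[0,1]$. For small $r_2$, all the stated bounds hold. ∎

The next lemma replaces perfect slip by a layer of positive viscosity.

**Lemma 7.** *Let $z^\circ$ be a motion on $[0,1]$ with input $(1,0)$ and output $(b^\circ,q^\circ)$, and let $r',C_2>0$. There is $\epsilon>0$ with the following property. Suppose a motion on $[0,\ell]$ satisfies*
$$a\ge1/C_2,\quad\|v\|_{C^k}\le C_2,\quad\hat\varphi:=\int_0^ta<1,\quad p=0,\quad q=\tfrac34q^\circ(\hat\varphi)a.$$
*Then it is the root of a laminate with three leaves. One is true of viscosity $\epsilon^2$. The other two are time changes, with clock $\hat\varphi$, of motions within $r'$ of $z^\circ$. The weights and initial angles are fixed, and agreement of branches on an initial interval is preserved.*

*Proof.* Turn the root by $\beta_1$, with $\beta_1(0)=2\epsilon$, and split it equally into $F_1$ and $Y$. Turn $Y$ by $\beta_2$, with $\beta_2(0)=-3\epsilon$, and split it equally into $F_2$ and the true leaf $K$. Give each $F_j$ the component $b=b^\circ(\hat\varphi)a$. This determines $v$ at every node.

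All error terms below are in $C^k$, uniformly in the root. By (3),
$$\beta_1=2\epsilon e^{\hat\varphi}(1+\mathcal O(\epsilon)),\qquad\beta_2=-3\epsilon e^{\hat\varphi}(1+\mathcal O(\epsilon)).$$
The component $p$ of $Y$ must equal $q\sin\beta_1$ in the first frame and $\epsilon^2b_K$ in the second. So its normal stress in the second frame must be
$$q_Y=\frac{\epsilon^2b_K\cos\beta_2-q\sin\beta_1}{\sin\beta_2}=\tfrac23q+\mathcal O(\epsilon).$$
By subtraction, each $F_j$ has stress $\frac43q+\mathcal O(\epsilon)=q^\circ(\hat\varphi)a+\mathcal O(\epsilon)$. Its $v$ is $a+ib^\circ(\hat\varphi)a+\mathcal O(\epsilon)$. Undo the time change and take $\epsilon$ small. ∎

## 6. Closing the recursion

Make the following choices, in this order.

1. Apply Lemma 5 to $\mathcal E(e_0,r_0,\frac12)$, with input $(1,0)$ and $L=1$. This gives a motion with output $(b^P,q^P)$, where $q^P>0$, and a radius $r^P$. Single motions in this ball decompose into true leaves and time changes of programmable motions.
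2. Apply Proposition 6 with $c_0=\frac38+\frac12q^P$ and $r_1=r^P/4$.
3. On $[0,\ell]$, let $\mathcal E=\mathcal E\big(\frac12(e_0+e_1),r,\tau_0\big)$, with $r$ small in terms of the preceding choices.
4. Apply Lemma 5 to $\mathcal E$, with input $(1,0)$, $L=1$ and $\tau=\tau_1/C_1$. This gives $z^\circ$ and $r'$. We require that $q^\circ$ have an extension to $[-1,1]$ within $r^P/4$ of $1$.
5. Apply Lemma 7 to $z^\circ$ and $r'$, with $C_2$ large in terms of $C_1$ and $b^P$.

None of these choices depends on $\mu$. Fix $M$ so that $[M^{-1},M]$ contains all viscosities prescribed so far.

An element of $\mathcal E$ with outputs $(e^A,e^B)$ is the midpoint of two shear pairs. The first is diagonal, with output $2e^A-e_1$, and is programmable. The second has outputs $(e_1,\ e_1+2e^B-2e^A)$, so Proposition 6 applies to it.

Each resulting slip pair is again the midpoint of two pairs. The first is the time change, by its clocks $\varphi$, of the *single* motion with input $(1,0)$ and output
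$$\big(b^P,\ 2c-\tfrac34q^\circ(\cdot-\varphi(0))\big).$$
This motion lies in the ball of choice 1. The second pair satisfies the hypotheses of Lemma 7. Its two non-true leaves are time changes of pairs in the ball of choice 4.

We have decomposed every element of $\mathcal E$, with a fixed tree and fixed weights, into true leaves, time changes of programmable motions, and time changes of elements of $\mathcal E$.

**Densities.** Give the programmable leaves a fixed density in $I_0$. Give the $\mathcal E$-leaves the weighted mean $\rho_*$ of the densities of all the other leaves. The root then also has density $\rho_*$. Varying the programmable density in $I_0$, with $\rho_*$ fixed, varies the density of the root over an open interval $I_*\subset J$ containing $\rho_*$.

From now on, elements of $\mathcal E$ have density in $I_*$. Since $I_*$ is open, the balls in Lemma 5 may be taken to include perturbations of the density.

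**Proposition 8.** *There is $c_*>0$ such that every element of $\mathcal E$ is the root of a laminate whose leaves are true or time changes of elements of $\mathcal E$. The latter occur two at a time as the leaves $H_1,H_2$ of bridges, with clocks less than $\ell$. At each time, in each branch, they carry at most a fraction $1-c_*$ of the power.*

*Proof.* We must remove the programmable leaves. After restriction and translation, we may assume their clocks start at $0$.

Let $z$ be programmable on $[0,L]$. Apply Lemma 5 to $\mathcal E$ with input $(0,1)$ on $[0,L]$, and call the centre of the ball $z^\circ$. For small $\theta>0$ we have $(z-\theta z^\circ)/(1-\theta)\in\mathcal C_L$. Approximate this motion by the root $z'$ of a laminate with true leaves. Then $z=(1-\theta)z'+\theta z''$ with $z''$ in the ball, and Lemma 5 decomposes $z''$.

All leaves have nonnegative power. The true leaf of Proposition 6 has fixed weight and power bounded below, while the power on $\mathcal E$ is bounded above. This gives $c_*$. ∎

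We now construct an open set of pairs. "Open" always means open in each $Z_\tau$.

For $0<\tau<\ell$, apply Lemma 5 to $\mathcal E$ with input $(0,1)$ and $L=\ell$. Let $\mathcal D_\tau$ be the set of shear pairs in the resulting ball. Let $\mathcal E^\sharp$ consist of the finite convex combinations of one element of $\mathcal E$, with positive weight, and elements of the sets $\mathcal D_\tau$.

The set $\mathcal E^\sharp$ is open among shear pairs. Indeed, we can split off a small multiple of the diagonal centre of $\mathcal D_\tau$ from the $\mathcal E$-component. That term absorbs any small perturbation in $Z_\tau$.

Let $\mathcal B$ be the set of roots of bridges on $[0,T]$ whose leaves $H_j$ are time changes of elements of $\mathcal E^\sharp$, with clocks less than $\ell$. It is open by Lemma 4. Let $\mathcal U$ be the set of roots of laminates whose leaves are true or in $\mathcal B$, with at least one in $\mathcal B$. Define the *defect*
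$$\Phi(z)=\sum_{A,B}\int_0^T|\sigma-\mu(\rho)v|^2\,dt.$$

**Proposition 9.**

*(a) The set $\mathcal U$ is open. Its elements have density in $J$ and satisfy (4) with a uniform constant.*

*(b) If the leaves of a laminate are true or in $\mathcal U$, with at least one in $\mathcal U$, then its root is in $\mathcal U$.*

*(c) Every $z\in\mathcal U$ is the root of laminates with all nodes in $\mathcal U$ and arbitrarily small mean defect at the leaves.*

*Proof.* Openness follows from Lemma 2 and the openness of $\mathcal B$. The bounds in (a) hold for true motions and for $\mathcal E$, and they pass to time changes and roots. Part (b) follows from the definition.

For (c), decompose $z$ into true leaves and time changes of elements of $\mathcal E$. Apply Proposition 8 successively $n+1$ times, and stop at the roots of the last bridges. The non-true leaves then lie in $\mathcal B$ and carry at most a fraction $(1-c_*)^n$ of the power. By (4), the mean defect is small for large $n$.

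It remains to move the true leaves into $\mathcal U$. View the laminate as a machine. For a true leaf, let $z=z_0,z_1,\dots,z_l$ be the route to it. Let $N_0$ be a single leaf with the law $\sigma=v+r$ satisfied by $z$. Inductively, let $N_j$ split into $N_{j-1}$, with weight $\epsilon$, and the machine below $z_j$, with weight $1-\epsilon$. Perform this splitting in the frame in which $z_{j-1}$ and $z_j$ have a common input.

Replace each true leaf by its machine $N_l$, and keep the input of the root. At $\epsilon=0$, each $N_j$ carries the pair $z_j$. By Lemma 1, for small $\epsilon>0$ all nodes are close to their values at $\epsilon=0$. The non-true leaves, including the copies of $N_0$, therefore stay in $\mathcal U$. By (b), the roots of the machines $N_l$ are in $\mathcal U$.

Cut the tree at those roots. We obtain a laminate in $\mathcal U$ with small mean defect, whose root $z^\epsilon$ has the same input as $z$ and tends to $z$. Finally, write $z=(1-\theta)z^\epsilon+\theta\tilde z$. Choose $\theta$ small, and then $\epsilon$ so small that $\tilde z$ is close to $z$ and lies in $\mathcal U$. ∎

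## 7. Construction of the solutions

A *subsolution* consists of a smooth flow $X_t$ of area-preserving diffeomorphisms of $\mathbb T^2$ with $X_0=\mathrm{id}$, its velocity $u$, a smooth density $\rho=\rho_0\circ X_t^{-1}$, and a smooth traceless symmetric field $S$, such that
$$\rho(\partial_t+u\cdot\nabla)u=\operatorname{div}S-\nabla\pi\tag{18}$$
for some smooth $\pi$.

Write $(n_1,n_2)^\perp=(n_2,-n_1)$. For a label $\alpha\in\mathbb T^2$ and a unit vector $\xi$, let $N=(\nabla X_t)^{-T}\xi$ and $n=N/|N|$. The motion $z(\alpha)$ has density $\rho_0(\alpha)$ and
$$v=2\big(n\cdot Du\,n+i\,n^\perp\cdot Du\,n\big),\qquad\sigma=n\cdot Sn+i\,n^\perp\cdot Sn,$$
evaluated along the trajectory of $\alpha$.

Rotating $n$ by $\beta/2$ multiplies $(v,\sigma)$ by $e^{i\beta}$. The angular velocity of $n$ is $(b+\operatorname{curl}u)/2$. Hence changing $\xi$ is exactly the turning (3). Also $\Pi=S:Du$ and $|S-2\mu Du|^2=2|\sigma-\mu v|^2$.

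### An initial pair

Let $\Sigma=\{|\alpha_2|<1\}$ and $\rho_1=\varrho(1)$. Apply Lemma 5 to $\mathcal E$ with input $(0,1)$ and $L=\rho_1+1$. Let the centre of the ball have density $\rho^\circ$ and output $(b^\circ,q^\circ)$, with $b^\circ>0$.

Let $\lambda(y)\ge0$ be a small multiple of a smooth function that is positive exactly on $(-1,1)$. Put
$$\rho=(1-\lambda)\rho_1+\lambda\rho^\circ,\qquad p_0=e^{-t/\rho_1}\cos y,\qquad\varphi_0=\int_0^tp_0 .$$
Solve the linear parabolic problem
$$\rho U_t=p_y,\qquad U_y=\big(1-\lambda+\lambda b^\circ(\varphi_0)\big)p,\qquad U(0,y)=\sin y.$$
Then $u=(U(t,x_2),0)$, $S_{12}=p$ and $S_{22}=\pi=\lambda q^\circ(\varphi_0)p$ define a subsolution.

Its motions are true outside $\Sigma$. Inside $\Sigma$, they are convex combinations of a true motion and a time change of a shear motion, the latter with weight $\lambda>0$. As the amplitude of $\lambda$ tends to zero, $p\to p_0$ smoothly. So for small amplitude this shear motion lies in the ball of Lemma 5, and $z(\alpha)\in\mathcal U$ on $\Sigma$.

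This is branch $A$. For branch $B$, choose a nonzero $g\in C_c^\infty(-1,1)$ with $\int\rho g=0$. Choose a small $s(t)$ that vanishes near $0$ and has $s(T)\ne0$. Add $sg$ to $U$, and add $\dot s\int_{-1}^y\rho g$ to $S_{12}$. Equation (18) still holds. By openness, the resulting pairs $z(\alpha)$ lie in $\mathcal U$ for $\alpha\in\Sigma$. Moreover $u^A(T)\ne u^B(T)$.

Call a pair of subsolutions *admissible* if:

- its branches agree on some initial time interval;
- $z(\alpha)\in\mathcal U$ for every $\alpha\in\Sigma$;
- for labels outside a closed substrip of $\Sigma$, the flow, density and $S$ of each branch are those of the initial pair, up to a time-dependent vertical translation of size less than $1/4$.

### One oscillation

**Lemma 10.** *Take an admissible pair, a disc $B\Subset\Sigma$, and a direction $\xi$. Let $d=(\rho_d,ib,q)$ be a pair with zero input. Let $\chi\in C_c^\infty(B)$, and let $h$ be smooth and periodic with mean zero. Suppose that $z(\alpha)+\chi(\alpha)h(\vartheta)d\in\mathcal U$ for all $\alpha\in\Sigma$ and all $\vartheta$.*

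*Then, along a sequence $\varepsilon\to0$, there are admissible pairs with*
$$z'(\alpha)=z(\alpha)+\chi(\alpha)h(\xi\cdot\alpha/\varepsilon)\,d+o(1)\tag{19}$$
*in a fixed $Z_\tau$, uniformly in $\alpha$. Moreover,*
$$u'\to u\ \text{uniformly},\qquad\rho_0'\rightharpoonup\rho_0,\qquad\rho'\rightharpoonup\rho,\qquad\sup_t\Big|\int(\Pi'-\Pi)\Big|\to0.\tag{20}$$

*Proof.* We treat each branch by the same procedure, which preserves agreement on an initial interval. Call a function of $(t,\alpha,\vartheta)$ *regular* if it is periodic in $\vartheta$ and all its derivatives are bounded uniformly in $\varepsilon$. We evaluate it at $\vartheta=\xi\cdot\alpha/\varepsilon$. In this proof, $\mathcal O(\varepsilon^j)$ denotes $\varepsilon^j$ times a regular function.

**Flow and density.** Let $h_2$ be periodic with $h_2''=h$. Let $Y_t$ be the flow, in label space, of
$$W=\nabla^\perp\big(\varepsilon^2\chi\,b\,|N|^{-2}h_2(\vartheta)\big).$$
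We have $W=\mathcal O(\varepsilon)$ and $W\cdot\nabla\vartheta=\mathcal O(\varepsilon)$. Writing the flow equation in the variables $(\alpha,\vartheta)$ shows that $Y_t^{\pm1}$ changes both by $\mathcal O(\varepsilon)$. Set
$$\rho_0'=\rho_0+\rho_d\chi h(\vartheta),\qquad X'=\Psi_t\circ X_t\circ Y_t,\qquad\Psi_t(x)=\big(x_1+s_1(t)\chi_1(x_2),\ x_2+s_2(t)\big).$$
Here $\chi_1\ge0$ is a fixed nonzero bump supported in $|x_2|<\frac12$.

Choose $s_1,s_2$, with $s_j(0)=0$, so that $\int\rho_0'\,\partial_tX'$ equals the constant total momentum of the old subsolution. This determines them by integration in time, followed by division by the positive numbers $\int\rho_0'\,\chi_1((X\circ Y)_2)$ and $\int\rho_0'$ respectively. Since $h$ has mean zero, $s_j=\mathcal O(\varepsilon)$.

Use the coordinates $x=\Psi_tX_t(\alpha)$. In them, the new material derivative is $\partial_t+W\cdot\nabla$, which preserves regular functions. Since $(\nabla X)\xi^\perp=N^\perp$,
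$$\nabla u'=\nabla u+\chi h\,b\;n^\perp\otimes n+\mathcal O(\varepsilon).$$
The velocity, the acceleration and the material normal associated with $\xi$ all change by $\mathcal O(\varepsilon)$.

**Stress.** Take the old total stress $S-\pi I$ as a function of $(t,\alpha)$, and add $-2\chi h\,q\;n^\perp\otimes n^\perp$. Here $n$ is the unit normal to the level sets of $\vartheta$ in $x$. The traceless part of this term gives the change of $\sigma$ required in (19). Its divergence has no term of order $\varepsilon^{-1}$.

The residual in (18) is therefore regular, and its $\vartheta$-mean is $\mathcal O(\varepsilon)$. Its oscillating part is supported in $B$.

For any vector $w$ and any $N\ne0$, there is a symmetric matrix $Q$ with $QN=w$, linear in $w$ and smooth in $N$. Applying this to a mean-zero $\vartheta$-primitive, we can cancel an oscillating residual of order $\varepsilon^j$ by a symmetric stress of order $\varepsilon^{j+1}$. The new error has order $\varepsilon^{j+1}$.

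Fix an integer $l$. After finitely many such corrections, the residual $f$ satisfies $\|f\|_{C^{l+1}_{t,x}}\le C\varepsilon$. Conservation of momentum gives $\int f\,dx=0$. Outside a horizontal strip that is the image of a closed substrip of $\Sigma$, we have $f=(0,\rho\ddot s_2)$, which is independent of $x_1$.

Write $f=\bar f(t,x_2)+\tilde f$, where $\tilde f$ has zero $x_1$-mean. Define a symmetric field by
$$Q_{12}=\int^{x_2}\!\bar f_1+\partial_1^{-1}\tilde f_2,\qquad Q_{11}=\partial_1^{-1}\big(\tilde f_1-\partial_2\partial_1^{-1}\tilde f_2\big),\qquad Q_{22}=0,$$
integrating from the lower edge of the strip. Then $Q$ is supported in the strip, $\|Q\|_{C^l}\le C\varepsilon$, and $f-\operatorname{div}Q=(0,\bar f_2)$ is a periodic gradient. Adding $Q$ and adjusting the pressure gives an exact subsolution.

Letting $l\to\infty$ slowly as $\varepsilon\to0$ proves (19). Admissibility follows from the openness of $\mathcal U$ and compactness, since the motions are unchanged outside a fixed closed substrip. The limits (20) follow because $h$ has mean zero, $X'\to X$ uniformly, and $\Pi$ is affine in the direction $d$. ∎

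### Proof of the Theorem

On $\mathcal U$, put $\Phi_0=\Phi$ and
$$\Phi_{n+1}(z)=\inf\{\theta\Phi_n(z_1)+(1-\theta)\Phi_n(z_2)\}.$$
The infimum is over all splittings of $z$ with $z_1,z_2\in\mathcal U$, including the trivial one. A splitting can be translated to nearby pairs in its own frame, so each $\Phi_n$ is upper semicontinuous. Proposition 9(c) gives $\Phi_n\downarrow0$.

We claim that any admissible pair can be replaced by one satisfying
$$\int_\Sigma\Phi_n(z')\le\int_\Sigma\Phi_{n+1}(z)+\delta,\tag{21}$$
for any $\delta>0$, with arbitrarily small change in the sense of (20).

At each Lebesgue point of the bounded function $\Phi_{n+1}(z(\cdot))$, choose a nearly optimal splitting. On all sufficiently small discs around that point, its translates have endpoints in $\mathcal U$ and cost at most slightly more. By Proposition 9(b), the connecting segments also lie in $\mathcal U$.

Vitali's theorem gives finitely many disjoint such discs covering all but an arbitrarily small part of $\Sigma$. Apply Lemma 10 to them successively. Take $0\le\chi\le1$ equal to $1$ on most of the disc. Let $h$ range over the parameter interval of the segment and take its two endpoint values, in nearly the prescribed proportions, on most of a period. Upper semicontinuity and (19) then give (21).

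By dominated convergence, $\int_\Sigma\Phi_n(z)\to0$. Applying (21) $n$ times therefore makes $\int_\Sigma\Phi(z')$ arbitrarily small. Repeating this, we obtain admissible pairs indexed by $j$ such that, in both branches:

- $S^j-2\mu(\rho^j)Du^j\to0$ in $L^2_{t,x}$;
- $u^j$ converges uniformly, and the total change is so small that $u^A(T)\ne u^B(T)$ persists in the limit;
- $\sup_{j,t}\int\Pi^j<\infty$.

By (4) and Korn's identity, $u^j$ is bounded in $H^1$, uniformly in $j$ and $t$.

Let $f_j$ stand for any of $\rho_0^j$, $\rho^j$, $\nabla u^j$, in its $L^2$ space. These sequences are bounded. By (20), we can also arrange that
$$|\langle f_{j+1}-f_j,f_i\rangle|\le2^{-j}\qquad(i\le j).$$
Then, for $j>i$,
$$\|f_j-f_i\|^2\le\|f_j\|^2-\|f_i\|^2+2^{2-i}.$$
It follows that $\|f_j\|$ converges, and then that $f_j$ is Cauchy. Thus $\rho_0^j$, $\rho^j$ and $\nabla u^j$ converge strongly in $L^2$, and $S^j\to2\mu(\rho)Du$ in $L^2$.

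We may now pass to the limit in the transport equation and in the conservative form of (18). Both limits solve (1) and have the regularity stated in the Theorem. They have the same initial data, because the two branches do at every stage. They are distinct, because $u^A(T)\ne u^B(T)$.

Finally, every subsolution satisfies
$$\tfrac12\int\rho^j|u^j|^2(t)+\int_0^t\!\!\int S^j:Du^j=\tfrac12\int\rho_0^j|u_0^j|^2 .$$
The transport equation gives $\rho^j(t)\rightharpoonup\rho(t)$ for every $t$. Together with the convergences above, this yields equality in (2). ∎
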